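\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainPrime}{Theorem \ref{main}$'$}
\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\begin{document}
\title{Rich planes and the Szemer\'edi--Trotter problem for well-spaced sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A subset of the unit cube in $\RR^d$ is well-spaced if its points are $1/W$-separated. The Szemer\'edi--Trotter problem for such sets asks how many $\delta$-neighborhoods of $k$-planes can contain $r$ of the points. Guth, Solomon, and Wang answered this question in the plane. Bradshaw extended their bound to tubes in higher dimensions, where it is no longer sharp. We answer the question for all $k$ and $d$, up to factors of $\delta^{\pm\eps}$. The grid is always extremal, and the answer is a power law in $r$ whose coefficient jumps at finitely many explicit thresholds. The same result covers incidences between well-spaced $a$-planes and arbitrary $b$-planes, for all $a\neq b$.
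\end{abstract}

\section{Introduction}

A set $P\subset[0,1)^d$ is called \emph{$W$-well-spaced} if any two of its points have distance at least $1/W$. Such a set has $O(W^d)$ points, and the basic example is the grid $W^{-1}\ZZ^d\cap[0,1)^d$. A line, plane, or tube is \emph{$r$-rich} if it contains at least $r$ points of $P$. The Szemer\'edi--Trotter theorem \cite{ST} says that $M$ points in $\RR^2$ determine $O(M^2/r^3+M/r)$ lines that are $r$-rich, for $r\geq 2$. If lines are replaced by $1\times\delta$ tubes, then this bound fails unless a spacing condition is imposed. Guth, Solomon, and Wang \cite{GSW} proved, in a dual formulation, that it holds for well-spaced sets with a loss of $\delta^{-\eps}$, once $r$ exceeds the number of points in an average tube. Variants of their theorem appear in \cite{FGR,TZ}, and an estimate for sets that are nearly well-spaced is one of the ingredients in Ren and Wang's proof of the Furstenberg set conjecture \cite{RW}.

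Less is known in higher dimensions. Bradshaw \cite{Bra} proved that the planar bound $\delta^{-\eps}W^{2d}r^{-3}$ holds for tubes in $\RR^d$. For lines rather than tubes, Solymosi and Vu \cite{SV} obtained the stronger bound $O(W^{2d}r^{-(d+1)})$, which is attained by the grid; see also \cite{LS}. For hyperplanes, Elekes and T\'oth \cite{ET} proved a bound with main term $M^dr^{-(d+1)}$ under a non-degeneracy hypothesis. Discretized incidence estimates for planes have recently been obtained under non-concentration hypotheses of Frostman type \cite{CS,CSWZ}. To our knowledge, the sharp bound for well-spaced sets was not known for any $d\geq 3$, even for tubes. In this paper we will determine it for planes of every dimension.

Fix $1\leq k<d$, let $D=k(d-k)$, and write the points of $\RR^d$ as $(y,z)\in\RR^{d-k}\times\RR^k$. Throughout, $\delta=2^{-N}$ for a positive integer $N$, and $1\leq W\leq\delta^{-1}$.

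\begin{defn}\label{plateDefn}
Let $\theta$ be a $(d-k)\times k$ matrix with entries in $\delta\ZZ\cap[-1,1)$, and let $c\in(\delta\ZZ)^{d-k}$. The \emph{plate} with slope $\theta$ and intercept $c$ is
\[
T(\theta,c)=\big\{(y,z)\in[0,1)^d\colon y-\theta z\in c+[0,\delta)^{d-k}\big\}.
\]
Plates are indexed by the pairs $(\theta,c)$. We write $\TT_r(P)$ for the set of $r$-rich plates.
\end{defn}

After permuting the coordinates, every $k$-plane is the graph of an affine map whose linear part has entries in $[-1,1]$, and its $\delta$-neighborhood in $[0,1)^d$ is covered by $O(1)$ plates. Thus, up to constant factors, counting rich plates is the same as counting rich $\delta$-neighborhoods of $\delta$-separated $k$-planes. Define
\begin{equation}\label{defnMuR}
\mu=\delta^{d-k}W^d,\qquad R_j=W^j\delta^{\max(j-k,\,0)},\quad j=0,\ldots,d.
\end{equation}
An average plate contains about $\mu$ points of the grid. A plate that contains a coordinate $j$-plane, or that is centered on a $k$-plane inside one, typically contains about $R_j$ points from that $j$-plane. Note that $R_0=1$, $R_d=\mu$, and $\max_jR_j=R_k=W^k$.

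\begin{thm}\label{main}
For all $\eps>0$, there exists $\delta_0=\delta_0(d,\eps)>0$ so that the following is true for $\delta\leq\delta_0$. If $P\subset[0,1)^d$ is $W$-well-spaced and $r\geq1$, then
\begin{equation}\label{mainBound}
\#\TT_r(P)\leq\delta^{-\eps}\,\frac{\delta^{-D}\,\#P}{r^{d+1}}\,\max\big\{\mu^j\colon 0\leq j\leq d,\ R_j\geq\delta^{\eps}r\big\}.
\end{equation}
\end{thm}

The maximum of the empty set is understood to be 0. If $r\leq\max(1,\mu)$, then one cannot improve on the trivial estimate $\#\TT_r(P)\lesssim\delta^{-D}\#P/r$ by more than a constant factor at the top of this range, and if $r$ is much larger than $W^k$ then there are no $r$-rich plates. In between, the grid shows that Theorem \ref{main} is sharp.

\begin{thm}\label{sharp}
There exists $c=c(d)>0$ so that the following is true for all $\eps>0$ and $\delta\leq\delta_0(d,\eps)$. If $P=W^{-1}\ZZ^d\cap[0,1)^d$ and $\max(1,\mu)<r\leq W^k$, then
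\[
\#\TT_{cr}(P)\geq\delta^{\eps}\,\frac{\delta^{-D}\,\#P}{r^{d+1}}\,\max\big\{\mu^j\colon 0\leq j\leq d,\ R_j\geq r\big\}.
\]
\end{thm}

We describe three special cases, ignoring factors of $\delta^{\pm\eps}$. Suppose that $\#P\sim W^d$ and that $r$ is larger than $\max(1,\mu)$. For tubes ($k=1$), the largest possible size of $\TT_r(P)$ is
\begin{equation}\label{tubeCase}
\frac{W^{2d}}{r^{d+1}}\max(1,\mu)^{j-1}\qquad\textrm{when}\quad W(\delta W)^{j}<r\leq W(\delta W)^{j-1},\quad 1\leq j\leq d-1.
\end{equation}
This improves the bound from \cite{Bra} by a factor of at least $(r/\max(1,\mu))^{d-2}$. It agrees with the Solymosi--Vu bound when $\mu\leq 1$. For thicker tubes, \eqref{tubeCase} shows that the Solymosi--Vu bound can fail even when $r$ is far above the average. For example, the grid in $\RR^3$ lies in about $W$ parallel planes, and most tubes inside these planes are roughly $\delta W^2$-rich.

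For slabs ($k=d-1$) with $\delta\geq W^{-d}$ and $r\leq W^{d-1}$, the answer is $(\#P)^dr^{-(d+1)}$. This is the Elekes--T\'oth bound, and no non-degeneracy hypothesis is needed. Finally, for any $k$ and any $\delta\leq W^{-d/(d-k)}$ we have $\mu\leq 1$, and summing \eqref{mainBound} over dyadic values of $r$ gives
\begin{equation}\label{moment}
\sum_T\#(P\cap T)^{d+1}\lesssim_\eps\delta^{-\eps}\sum_T\#(P\cap T).
\end{equation}
By Theorem \ref{sharp}, the exponent $d+1$ cannot be increased when $\mu\sim1$. It is the same exponent that occurs in the $k$-plane transform inequality of Drury and Christ \cite{Chr}.

\subsection{A sketch of the proof}

The arguments in \cite{GSW,Bra} rely on an $L^2$ estimate, obtained by separating high and low frequencies. Our proof does not use the Fourier transform. Its one substantial input is Maldague's version \cite{Mal} of the multilinear Kakeya theorem of Bennett, Carbery, and Tao \cite{BCT}. There are three steps.

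\medskip
\noindent{\bf Step 1: Boxes of every shape}\\
Choose a random incidence between a point $X\in P$ and a rich plate. Around $X$ we place a box that is aligned with the plate, and that has $k$ sides of length $2^{-v}$ and $d-k$ sides of length $2^{-s-v}$. Let $g(s,v)$ be the entropy of $X$ given this box. When $s=0$ the box is a cube, and the spacing hypothesis bounds $g(0,v)$ from above. When $(s,v)=(N,0)$ the box is the plate itself, so $g(N,0)$ is at least about $\log r$. The goal is to connect these two facts. Entropy has been used to pass between scales since the work of Hochman and Shmerkin \cite{HS}, and projection estimates for non-square boxes were developed by B\'enard and He \cite{BH}.

\medskip
\noindent{\bf Step 2: One step at a time}\\
After re-scaling, each box becomes a unit cube, and the thinner boxes inside it become plates. If the rich plates through a typical point have many different slopes at scale $2^{-s}$, then these slopes cannot concentrate near a low-dimensional Schubert variety, and multilinear Kakeya applies. In Sections \ref{kakeyaSec} and \ref{multiScaleSec} we use this to prove inequalities of the form
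\begin{equation}\label{informalStep}
g(s+\kappa,v)\leq\varphi\,g(s,v)+(1-\varphi)\,g(s,v+\kappa)+c_b(\varphi)\kappa,\qquad 0\leq\varphi\leq1.
\end{equation}
Here $b$ is the dimension of the set of slopes between scales $2^{-s}$ and $2^{-s-\kappa}$, rounded up to an integer, and the cost $c_b(\varphi)$ decreases as $b$ increases. The dichotomy between transversality and concentration comes from Bourgain and Guth \cite{BG}; it was combined with Maldague's theorem in \cite{GOZZ}. Brascamp--Lieb inequalities were applied to exceptional projections by Gan \cite{Gan}. Our treatment of the set of slopes follows the multi-scale analysis of Keleti and Shmerkin \cite{KS}.

\medskip
\noindent{\bf Step 3: A random walk and a linear program}\\
Iterating \eqref{informalStep} bounds $g(N,0)$ by the expected value of $g(0,v)$, where $v$ is the endpoint of a random walk. We are free to choose $\varphi$ separately at each step. In Section \ref{proofSec} we optimize these choices. The dual problem has one variable, and its optimum occurs at an integer. This integer is the index $j$ in \eqref{mainBound}.

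When $P$ is the grid, the re-scaled boxes contain lattices, and the argument resembles the parametric geometry of numbers \cite{DFSU}. In Section \ref{gridSec} we use this point of view to prove Theorem \ref{sharp}.

\subsection{Well-spaced points versus well-spaced planes}\label{matrixSec}

We will prove a more general form of Theorem \ref{main}, in which the points are matrices. Let $n\geq1$, and write $x\in\RR^{d\times n}$ as $(y,z)$ with $y\in\RR^{(d-k)\times n}$ and $z\in\RR^{k\times n}$. Definition \ref{plateDefn} makes sense in $[0,1)^{d\times n}$: the slopes are unchanged, and the intercepts are now $(d-k)\times n$ matrices. We keep the definitions \eqref{defnMuR}, and we let
\[
I_r(P)=\sum_{T\in\TT_r(P)}\#(P\cap T)\ \geq\ r\,\#\TT_r(P).
\]

\begin{mainPrime}
For all $\eps>0$, there exists $\delta_0=\delta_0(d,n,\eps)>0$ so that the following is true for $\delta\leq\delta_0$. If $P\subset[0,1)^{d\times n}$ is $W$-well-spaced and $r\geq1$, then
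\[
I_r(P)\leq\delta^{-\eps}\,\frac{\delta^{-D}\,\#P}{r^{d/n}}\,\max\big\{\mu^j\colon 0\leq j\leq d,\ R_j\geq\delta^{\eps}r^{1/n}\big\}.
\]
\end{mainPrime}

Theorem \ref{main} follows from the case $n=1$. We will show in Section \ref{gridSec} that the grid is extremal for every $n$.

To see what this says about planes, let $a<b<m$ and use coordinates $(u_1,u_2,u_3)\in\RR^a\times\RR^{b-a}\times\RR^{m-b}$ on $\RR^m$. Write $\bar u_1=(1,u_1)\in\RR^{a+1}$. The $a$-plane $\{u_2=z\bar u_1,\ u_3=y\bar u_1\}$ lies in the $b$-plane $\{u_3=c\bar u_1+\theta u_2\}$ precisely when $y-\theta z=c$. Thus Theorem \ref{main}$'$ with $(d,k,n)=(m-a,\,b-a,\,a+1)$ counts the $b$-planes that nearly contain many members of a well-spaced family of $a$-planes. Transposing the equation $y-\theta z=c$ exchanges the roles of the two planes, so the case $a>b$ corresponds to $(d,k,n)=(a+1,\,a-b,\,m-a)$. For example, when $b=0$ we obtain the following.

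\begin{cor}\label{planesCor}
Let $1\leq a<m$, let $\eps>0$, and let $\delta\leq\delta_0(m,\eps)$. Let $P\subset[0,1)^{(a+1)\times(m-a)}$ be $W$-well-spaced, and let $M=W^{(a+1)(m-a)}$. Consider the $a$-planes $\{(u,y+uz)\colon u\in\RR^a\}\subset\RR^m$ with $(y,z)\in P$, where $u$ and $y$ are row vectors. If
\[
r\geq\delta^{-\eps}\max\big(\delta^{m-a}M,\ M^{\frac{a-1}{a+1}}\big),
\]
then at most $\delta^{-\eps}M^{\frac{m}{m-a}}r^{-\frac{m+1}{m-a}}$ dyadic $\delta$-cubes in $[0,1)^m$ meet $r$ or more of these planes.
\end{cor}

\begin{proof}
Let $(d,k,n)=(a+1,a,m-a)$. If a plane meets the cube with lowest corner $(u,c)$, then its parameter $(y,z)$ lies in one of $O(1)$ plates with slope $-u$ and intercept $c+O(\delta)$. It therefore suffices to bound $\#\TT_{r/C}(P)$ for a constant $C$. Apply Theorem \ref{main}$'$ with $\eps/2n$ in place of $\eps$. Since $R_d^n=\delta^{m-a}M$ and $R_{a-1}^n=M^{(a-1)/(a+1)}$, the only index that can occur in the maximum is $j=a$. We have $\delta^{-D}\mu^a=M^{a/n}$ and $\#P\lesssim M$, and the result follows.
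\end{proof}

For $a=1$ and $m=2,3$, this is the estimate of Guth, Solomon, and Wang in the range $r\geq\delta^{-\eps}$. The exponents for $a=1$ and general $m$ are the ones conjectured in \cite{GSW}.

\section{A multilinear Kakeya inequality for entropy}\label{kakeyaSec}

\subsection{Notation}
We fix $d$, $k$, and $n$ for the rest of the paper, and implicit constants may depend on them. Logarithms are in base 2, and $u_+=\max(u,0)$. A \emph{$2^{-s}$-cube} is a half-open dyadic cube of side-length $2^{-s}$. If $u$ is a matrix, then $\lfloor u\rfloor_s$ is obtained by rounding each entry down to a multiple of $2^{-s}$. We identify the space of $(d-k)\times k$ matrices with $\RR^D$, and we define
\[
V_\theta=\{(\theta z,z)\colon z\in\RR^k\}\subset\RR^d,\qquad\theta\in\RR^D.
\]
For $U\subset\RR^d$, we write $U^n\subset\RR^{d\times n}$ for the set of matrices whose columns lie in $U$.

All random variables below take finitely many values, and $H$ denotes Shannon entropy. We will use the chain rule, the fact that conditioning does not increase entropy, and the inequality
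\begin{equation}\label{addCondition}
H(X\mid Y)\leq H(X\mid Y,Z)+H(Z\mid Y).
\end{equation}

\subsection{Schubert varieties and the cost function}
Let $\mathcal{S}$ be the set of integer pairs $(i,j)$ with $0\leq j\leq d$ and $(j+k-d)_+\leq i\leq\min(j,k)$. These are the pairs for which a $k$-dimensional and a $j$-dimensional subspace of $\RR^d$ can meet in dimension $i$. Define
\[
e(i,j)=i(j-i)+(k-i)(d-k).
\]

\begin{lem}\label{schubertLem}
Let $(i,j)\in\mathcal{S}$, let $U\subset\RR^d$ be a subspace of dimension $j$, and let $K$ be a power of $2$. Then $\{\theta\in[0,1]^D\colon\dim(V_\theta\cap U)\geq i\}$ meets the closures of $O(K^{e(i,j)})$ $K^{-1}$-cubes.
\end{lem}

\begin{proof}
A $k$-dimensional subspace $V$ with $\dim(V\cap U)\geq i$ can be written as $V'+V''$, where $V'\subset U$ has dimension $i$ and $V''\subset(V')^\perp$ has dimension $k-i$. The pairs $(V',V'')$ form a compact manifold of dimension $e(i,j)$, and the map $(V',V'')\mapsto V'+V''$ is smooth. Hence these subspaces $V$ are covered by $O(K^{e(i,j)})$ balls of radius $K^{-1}$ in the Grassmannian. By rotation invariance the constant does not depend on $U$. Finally, $\theta\mapsto V_\theta$ is bi-Lipschitz on $[0,1]^D$.
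\end{proof}

\begin{defn}
For $b\in\{0,\ldots,D\}$ and $\varphi\in[0,1]$, define
\[
c_b(\varphi)=\max\{i-\varphi j\colon(i,j)\in\mathcal{S},\ e(i,j)\geq b\}.
\]
\end{defn}

Since $e(0,0)=D$, we have $c_b\geq0$. The function $c_b$ is convex and piecewise linear. Its slopes are integers, and its breakpoints are rational numbers with denominator at most $d$. We will need three of its values:
\begin{equation}\label{threeValues}
c_b(0)\leq k,\qquad c_b(1)=0,\qquad c_b(k/d)\leq(D-b)/d.
\end{equation}
The first two hold because $i\leq\min(j,k)$. The third follows from the identity
\[
D-e(i,j)-(di-kj)=(k-i)(j-i)\geq0.
\]

\subsection{The entropy inequality}
We will use the following result, which is Theorem 2 of \cite{Mal}.

\begin{thm}[Maldague]\label{maldagueThm}
Let $V_1,\ldots,V_J$ be subspaces of $\RR^m$, let $\pi_\alpha$ be the orthogonal projection onto $V_\alpha^\perp$, and let $p_1,\ldots,p_J\in[0,1]$. Let
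\[
a=\sup_{E}\Big(\dim E-\sum_\alpha p_\alpha\dim\pi_\alpha(E)\Big),
\]
where the supremum is over all subspaces $E\subset\RR^m$. There exists $\nu>0$, and for each $\gamma>0$ a constant $C$, with the following property. If $\mathcal{A}_\alpha$ is a finite family of affine planes of dimension $\dim V_\alpha$ whose directions are within $\nu$ of $V_\alpha$, and if $0<\rho<1$, then
\[
\int_{[-1,1]^m}\prod_{\alpha=1}^J\Big(\sum_{A\in\mathcal{A}_\alpha}\chi_{N_\rho(A)}\Big)^{p_\alpha}\leq C\rho^{m-a-\gamma}\prod_{\alpha=1}^J(\#\mathcal{A}_\alpha)^{p_\alpha}.
\]
\end{thm}

Here $N_\rho(A)$ is the $\rho$-neighborhood of $A$. By repeating planes (with arbitrarily small perturbations) and taking limits, we may attach a nonnegative weight to each plane, provided that $\#\mathcal{A}_\alpha$ is replaced by the total weight of $\mathcal{A}_\alpha$.

We can now formulate the main result of this section. Informally, if the planes through each cube have more than $b-1$ dimensions' worth of slopes at one fixed scale, then a typical plane sees only a limited part of the entropy of the cubes.

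\begin{prop}\label{entropyKakeya}
For all $\gamma\in(0,1)$ and all sufficiently large $K=2^t$, there exists $C=C(\gamma,K)$ so that the following is true. Let $b\in\{0,\ldots,D\}$, and let $S$ be a set of $K^{-1}$-cubes in $[0,1)^D$ with $\#S\geq K^{b-1+\gamma}$. Let $\kappa\geq t$ be an integer, and let $(Y,L)$ be a pair of random variables with these properties.
\begin{itemize}
\item[(i)] $Y$ is a $2^{-\kappa}$-cube in $[0,1)^{d\times n}$.
\item[(ii)] $L$ determines a slope $\theta(L)\in[0,1)^D$ and a translate $A(L)$ of $V_{\theta(L)}^n$, and $Y\subset N_\rho(A(L))$ with $\rho=3dn2^{-\kappa}$.
\item[(iii)] Given any value of $Y$, the $K^{-1}$-cube containing $\theta(L)$ is uniformly distributed on $S$.
\end{itemize}
Then for all $\varphi\in[0,1]$,
\begin{equation}\label{entropyKakeyaEqn}
H(Y\mid L)\leq\varphi H(Y)+n\,c_b(\varphi)\kappa+(nk+1)\gamma\kappa+C.
\end{equation}
\end{prop}

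\begin{proof}
The inequality is trivial for $\varphi=1$. Its right-hand side is affine in $\varphi$ between consecutive rationals with denominator at most $d$, so we may suppose that $\varphi<1$ is such a rational. Then $q=(1-\varphi)^{-1}\leq d$. There are finitely many choices of $b$, $S$, and $\varphi$, so our constants may depend on them.

\medskip
\noindent{\bf Step 1: The Brascamp--Lieb exponent.}\\
Let $\alpha$ range over $S\times\{1,\ldots,d\}$, let $J=d\,\#S$, and let $p_\alpha=q/J\leq1$. For each $\alpha=(Q,l)$, let $\theta_\alpha$ be any point in the closure of $Q$. We claim that the exponent $a$ from Theorem \ref{maldagueThm}, for the subspaces $V_{\theta_\alpha}^n\subset\RR^{d\times n}$, satisfies
\begin{equation}\label{boundOnA}
a\leq a_0:=qn\big(c_b(\varphi)+k\gamma\big).
\end{equation}
Indeed, $a$ is the maximum of
\[
F(E)=(1-q)\dim E+\frac{q}{J}\sum_\alpha\dim(E\cap V_{\theta_\alpha}^n).
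\]
We have $F(E+E')+F(E\cap E')\geq F(E)+F(E')$, so the sum of two maximizers is a maximizer. Hence there is a maximizer $E$ that contains all the others. Since $F$ is invariant under right multiplication by $GL_n(\RR)$, so is $E$. Invertible matrices span $\RR^{n\times n}$, and therefore $E=U^n$ for some subspace $U\subset\RR^d$. Let $j=\dim U$ and $i_\alpha=\dim(U\cap V_{\theta_\alpha})$. Then
\[
F(E)=\frac{qn}{J}\sum_\alpha(i_\alpha-\varphi j).
\]
If $e(i_\alpha,j)\geq b$, then $i_\alpha-\varphi j\leq c_b(\varphi)$. By Lemma \ref{schubertLem}, the proportion of indices $\alpha$ with $e(i_\alpha,j)\leq b-1$ is $O(K^{b-1}/\#S)=O(K^{-\gamma})$, which is at most $\gamma$ when $K$ is large. For these indices we use $i_\alpha-\varphi j\leq k\leq c_b(\varphi)+k$. This proves \eqref{boundOnA}.

\medskip
\noindent{\bf Step 2: A weighted Kakeya inequality.}\\
For $Q\in S$, let $\omega_Q$ be the distribution of $L$ conditioned on the event $\theta(L)\in Q$. For each $2^{-\kappa}$-cube $B\subset[0,1)^{d\times n}$, define
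\[
f_Q(B)=\omega_Q\{\ell\colon B\subset N_\rho(A(\ell))\}.
\]
The tuples $(\theta_\alpha)$ from Step 1 form a compact set, so finitely many of the neighborhoods provided by Theorem \ref{maldagueThm} cover it. Divide each $Q\in S$ into equal sub-cubes, chosen so small that every product of sub-cubes lies in one of these neighborhoods. Their number depends only on $K$. Split each $f_Q$ accordingly, use $(\sum u_l)^p\leq\sum u_l^p$ for $p\leq 1$, and apply Theorem \ref{maldagueThm} to each resulting term. Since each $\omega_Q$ has total weight 1, we obtain
\begin{equation}\label{weightedKakeya}
\sum_B\prod_{Q\in S}f_Q(B)^{q/\#S}\leq C'2^{(a_0+\gamma)\kappa},\qquad C'=C'(\gamma,K).
\end{equation}

\medskip
\noindent{\bf Step 3: From weights to entropy.}\\
This step is an instance of the duality between Brascamp--Lieb inequalities and entropy \cite{CC}. Let $\EE_Q$ and $H_Q$ denote expectation and entropy conditioned on $\theta(L)\in Q$. By (iii), this conditioning does not change the distribution of $Y$. Let $\omega_Q(\cdot\mid B)$ be the distribution of $L$ given that $\theta(L)\in Q$ and $Y=B$. By (ii),
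\[
f_Q(B)\geq\EE_Q\Big[\frac{\omega_Q(L)}{\omega_Q(L\mid B)}\ \Big|\ Y=B\Big].
\]
Taking logarithms, applying Jensen's inequality, and averaging over $B$, we find that
\[
\EE\log f_Q(Y)\geq H_Q(L\mid Y)-H_Q(L)=H_Q(Y\mid L)-H(Y).
\]
The average of $H_Q(Y\mid L)$ over $Q\in S$ is $H(Y\mid L)$. Let $p(B)$ be the probability that $Y=B$. A second application of Jensen's inequality, together with \eqref{weightedKakeya}, gives
\[
H(Y)+q\big(H(Y\mid L)-H(Y)\big)\leq\EE\log\frac{\prod_Qf_Q(Y)^{q/\#S}}{p(Y)}\leq(a_0+\gamma)\kappa+\log C'.
\]
Dividing by $q\geq1$, we obtain \eqref{entropyKakeyaEqn}.
\end{proof}

\section{The multi-scale structure of rich plates}\label{multiScaleSec}

In this section we will make Steps 1 and 2 of the sketch precise. Let $P$ and $r$ be as in Theorem \ref{main}$'$, and suppose $I_r(P)>0$. Write $w=\log W$. We choose our parameters in the following order: $\gamma\in(0,1/2)$ is small compared to $\eps$; then $K=2^t$ is large depending on $\gamma$; and then $N$ is large depending on $\gamma$ and $K$. Constants in $O(\cdot)$ do not depend on $\gamma$ or $K$, while constants in $O_K(\cdot)$ may depend on both. Let $N'$ be the largest multiple of $t$ with $N'\leq N$. A \emph{level} is a multiple of $t$ in $[0,N']$.

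\subsection{Uniform sets of slopes}
For each slope $\theta$, the plates with slope $\theta$ partition the unit cube. Let $\cI$ be the set of pairs $(x,\theta)$ such that $x\in P$ and the plate with slope $\theta$ through $x$ is $r$-rich. Thus $\#\cI=I_r(P)$. We first arrange that the slopes through different points branch in the same way.

\begin{lem}\label{uniformLem}
There is a set $\cI'\subset\cI$ with $\#\cI'\geq\delta^{2\gamma}\#\cI$, and a function $f$ on the levels with $f(0)=0$, so that each nonempty fiber $\Theta_x=\{\theta\colon(x,\theta)\in\cI'\}$ has the following properties.
\begin{itemize}
\item[(a)] $\Theta_x$ lies in one unit cube, and has at most one element in each $2^{-N'}$-cube.
\item[(b)] If $s<N'$ is a level, then each $2^{-s}$-cube that meets $\Theta_x$ contains exactly $2^{f(s+t)-f(s)}$ $2^{-s-t}$-cubes that meet $\Theta_x$.
\end{itemize}
In particular,
\begin{equation}\label{incidencesVsF}
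I_r(P)\leq\delta^{-2\gamma}2^{f(N')}\#P.
\end{equation}
\end{lem}

\begin{proof}
We can ensure (a) at the cost of a factor $(2K)^D$. Fix $x$, and consider the levels $s=N'-t,\ldots,0$ in decreasing order. At level $s$, sort the $2^{-s}$-cubes that meet the current set according to the integer part of the logarithm of the number of their occupied $2^{-s-t}$-cubes. This integer lies in $\{0,\ldots,Dt\}$. Keep the class that contains the most slopes. If it corresponds to the integer $u$, then keep exactly $2^u$ occupied sub-cubes in each of its cubes. The occupied sub-cubes contain equally many slopes, so we lose a factor of at most $2(Dt+1)$, and the finer levels are not disturbed.

Next, keep only those $x$ that produce the most popular sequence of integers $u$, where $x$ is weighted by its number of slopes. The total loss is at most $(2K)^D\big(2(Dt+1)^2\big)^{N/t}$. This is less than $\delta^{-2\gamma}$ if $t$ and then $N$ are large. Finally, $\#\Theta_x=2^{f(N')}$, which gives \eqref{incidencesVsF}.
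\end{proof}

The function $f$ is nondecreasing and $D$-Lipschitz. The next lemma cuts $[0,N']$ into short intervals, on each of which the growth of $f$ is described by one integer.

\begin{lem}\label{intervalsLem}
There are levels $0=s_0<\ldots<s_m=N'$ and integers $b_1,\ldots,b_m\in\{0,\ldots,D\}$, with $m=O(\sqrt N)$ and $\kappa_l:=s_l-s_{l-1}\leq2t\sqrt N$, so that for each $l$,
\begin{equation}\label{typeEqn}
f(s_{l-1}+t)-f(s_{l-1})\geq(b_l-1+\gamma)t,\qquad f(s_l)-f(s_{l-1})\leq(b_l+\gamma)\kappa_l.
\end{equation}
\end{lem}

\begin{proof}
Cut $[0,N']$ into blocks of length $t\lceil\sqrt N\rceil$; the last block may be shorter. Fix a block $[s^-,s^+]$. For $0\leq b\leq D$, let $u_b$ be a level in the block that minimizes $f(s)-(b-1+\gamma)s$, and let $u_{D+1}=s^+$. Since $f$ is nondecreasing, $u_0=s^-$. Adding the inequalities that express the minimality of $u_b$ and $u_{b+1}$ shows that $u_b\leq u_{b+1}$.

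We assign the integer $b$ to each interval $[u_b,u_{b+1}]$ of positive length. The first inequality in \eqref{typeEqn} follows from the minimality of $u_b$. The second follows from the minimality of $u_{b+1}$ if $b<D$, and from the Lipschitz bound if $b=D$. Each block produces at most $D+1$ intervals.
\end{proof}

\subsection{Entropy inside boxes}
Let $(X,\Theta)$ be uniformly distributed on $\cI'$. Write $X=(y,z)$ and $\theta_s=\lfloor\Theta\rfloor_s$. For each level $s$ and each integer $v\geq0$, define
\begin{equation}\label{defnG}
Z(s,v)=\big(\theta_s,\ \lfloor y-\theta_sz\rfloor_{s+v},\ \lfloor z\rfloor_v\big),\qquad g(s,v)=H\big(X\mid Z(s,v)\big).
\end{equation}
The variable $Z(s,v)$ specifies a box containing $X$, together with the slope of that box. We begin with the values of $g$ at the two extreme shapes.

\begin{lem}\label{endpointsLem}
For all $v\geq0$ we have $g(0,v)\leq nd(w-v)_++O(1)$. In addition,
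\[
g(N',0)\geq\log r-2\gamma N-O(1).
\]
\end{lem}

\begin{proof}
Each value of $Z(0,v)$ confines $X$ to a set of diameter $O(2^{-v})$. Such a set contains $O(1+2^{nd(w-v)})$ points of $P$, which gives the first claim.

Let $T$ be the plate with slope $\Theta$ that contains $X$. Then $H(X,T)=\log\#\cI'$, and $H(T)\leq\log\#\TT_r(P)\leq\log(\#\cI/r)$. Hence $H(X\mid T)\geq\log r-2\gamma N$. The plate $T$ determines $\theta_{N'}$, and it determines $y-\theta_{N'}z$ up to an error $O(2^{-N'})$. Thus $H(Z(N',0)\mid T)=O(1)$, and the second claim follows from \eqref{addCondition}.
\end{proof}

The main result of this section is the precise version of \eqref{informalStep}.

\begin{prop}\label{stepProp}
Let $s<s+\kappa$ be levels and let $b\in\{0,\ldots,D\}$. Suppose that $f(s+t)-f(s)\geq(b-1+\gamma)t$. Then for all integers $v\geq0$ and all $\varphi\in[0,1]$,
\[
g(s+\kappa,v)\leq\varphi\,g(s,v)+(1-\varphi)\,g(s,v+\kappa)+n\,c_b(\varphi)\kappa+O(\gamma\kappa)+O_K(1).
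\]
\end{prop}

\begin{proof}
Let $Z=Z(s,v)$, $Y=Z(s,v+\kappa)$, $Z'=Z(s+\kappa,v)$, and $L=(Z,Z')$.

\medskip
\noindent{\bf Step 1: Reduction to a single box.}\\
The variable $Z'$ determines $\theta_s$ and $\lfloor z\rfloor_v$. Since
\[
y-\theta_sz=(y-\theta_{s+\kappa}z)+(\theta_{s+\kappa}-\theta_s)z,
\]
it also determines $y-\theta_sz$ up to an error $O(2^{-s-v})$. Hence $H(Z\mid Z')=O(1)$. Two applications of \eqref{addCondition} give
\begin{equation}\label{splitEqn}
g(s+\kappa,v)\leq H(X\mid L)+O(1)\leq H(Y\mid L)+g(s,v+\kappa)+O(1).
\end{equation}
Next, $Y$ determines $Z$, and $(X,Z)$ determines $Y$. By the chain rule,
\begin{equation}\label{chainEqn}
H(Y\mid Z)=g(s,v)-g(s,v+\kappa).
\end{equation}
In light of \eqref{splitEqn} and \eqref{chainEqn}, it suffices to prove that
\begin{equation}\label{localGoal}
H(Y\mid L)\leq\varphi H(Y\mid Z)+n\,c_b(\varphi)\kappa+O(\gamma\kappa)+O_K(1).
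\end{equation}

\medskip
\noindent{\bf Step 2: Re-scaling the box.}\\
Given $Z=(\theta_s,y_0,z_0)$, define
\[
\tilde y=2^{s+v}(y-\theta_sz-y_0),\qquad\tilde z=2^v(z-z_0),\qquad\tilde\theta=2^s(\theta_{s+\kappa}-\theta_s).
\]
Then $(\tilde y,\tilde z)\in[0,1)^{d\times n}$ and $\tilde\theta\in[0,1)^D$. Once $Z$ is known, specifying $Y$ is the same as specifying the $2^{-\kappa}$-cube that contains $(\tilde y,\tilde z)$, and we identify $Y$ with this cube. We have
\[
\tilde y-\tilde\theta\tilde z=2^{s+v}(y-\theta_{s+\kappa}z)+2^{s+v}\big((\theta_{s+\kappa}-\theta_s)z_0-y_0\big).
\]
The variable $L$ determines $\tilde\theta$ and the second term on the right, and it determines each entry of the first term up to an error of $2^{-\kappa}$. Thus $Y$ lies in the $3dn2^{-\kappa}$-neighborhood of a translate of $V_{\tilde\theta}^n$ that depends only on $L$. This gives Items (i) and (ii) of Proposition \ref{entropyKakeya}.

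\medskip
\noindent{\bf Step 3: The slopes through a point.}\\
Let $S$ be the set of $K^{-1}$-cubes in $[0,1)^D$ that meet $2^s(\Theta_X-\theta_s)$. By Lemma \ref{uniformLem},
\[
\#S=2^{f(s+t)-f(s)}\geq K^{b-1+\gamma}.
\]
The same lemma shows that, given $(X,\theta_s)$, the $K^{-1}$-cube containing $\tilde\theta$ is uniformly distributed on $S$. The triple $(Y,Z,S)$ is a function of $(X,\theta_s)$, so Item (iii) holds after conditioning on any value of $(Z,S)$. We apply Proposition \ref{entropyKakeya} for each such value and take the average, to obtain
\[
H(Y\mid L,S)\leq\varphi H(Y\mid Z,S)+n\,c_b(\varphi)\kappa+O(\gamma\kappa)+O_K(1).
\]
Since $S$ takes at most $2^{K^D}$ values, we have $H(Y\mid L)\leq H(Y\mid L,S)+K^D$. Also $H(Y\mid Z,S)\leq H(Y\mid Z)$. This establishes \eqref{localGoal}.
\end{proof}

\section{Proof of Theorem \ref{main}$'$}\label{proofSec}

We keep the notation of Section \ref{multiScaleSec}. To optimize over the parameter $\varphi$ in Proposition \ref{stepProp}, we will use the Legendre transform of the cost function. Define
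\[
\psi_b(\tau)=\min_{0\leq\varphi\leq1}\big(c_b(\varphi)+\tau\varphi\big),\qquad0\leq\tau\leq d.
\]

\begin{lem}\label{legendreLem}
The function $\psi_b$ is affine on $[j,j+1]$ for each integer $0\leq j<d$. Moreover,
\begin{equation}\label{psiBounds}
\psi_b(\tau)\leq\min(\tau,k),\qquad d\,\psi_b(\tau)\leq D-b+k\tau.
\end{equation}
\end{lem}

\begin{proof}
The slopes of the convex function $\varphi\mapsto c_b(\varphi)+\tau\varphi$ are congruent to $\tau$ modulo 1. None of them changes sign as $\tau$ varies in $(j,j+1)$, so the same $\varphi$ attains the minimum for all of these $\tau$. This proves the first claim. For \eqref{psiBounds}, take $\varphi=0$, $1$, and $k/d$, and use \eqref{threeValues}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$'$]
Let $s_l$, $\kappa_l$, and $b_l$ be given by Lemma \ref{intervalsLem}.

\medskip
\noindent{\bf Step 1: The random walk.}\\
Let $\varphi_1,\ldots,\varphi_m\in[0,1]$ be arbitrary. Let $\xi_1,\ldots,\xi_m$ be independent random variables, where $\xi_l=0$ with probability $\varphi_l$ and $\xi_l=\kappa_l$ otherwise. By the first inequality in \eqref{typeEqn} and Proposition \ref{stepProp}, for every integer $v\geq 0$ we have
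\[
g(s_l,v)\leq\EE\,g(s_{l-1},v+\xi_l)+n\,c_{b_l}(\varphi_l)\kappa_l+O(\gamma\kappa_l)+O_K(1).
\]
Apply this for $l=m,m-1,\ldots,1$, starting from $v=0$. Since $m=O(\sqrt N)$, for large $N$ we obtain
\[
g(N',0)\leq\EE\,g\Big(0,\sum_l\xi_l\Big)+n\sum_l\kappa_lc_{b_l}(\varphi_l)+O(\gamma N).
\]
The sum $\sum\xi_l$ has mean $N'-\sum\varphi_l\kappa_l$, and its variance is at most $\sum\kappa_l^2\leq2tN^{3/2}$. Hence
\[
\EE\Big(w-\sum_l\xi_l\Big)_+\leq\Big(w-N'+\sum_l\varphi_l\kappa_l\Big)_++O_K(N^{3/4}).
\]
We now use both parts of Lemma \ref{endpointsLem}, and conclude that
\begin{equation}\label{primal}
\frac{\log r}{n}\leq\sum_l\kappa_lc_{b_l}(\varphi_l)+d\Big(w-N'+\sum_l\varphi_l\kappa_l\Big)_++O(\gamma N).
\end{equation}
The error term is uniform in $\varphi_1,\ldots,\varphi_m$.

\medskip
\noindent{\bf Step 2: Duality.}\\
Since $d\,u_+=\max_{0\leq\tau\leq d}\tau u$, the main term in \eqref{primal} is the maximum over $\tau\in[0,d]$ of
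\[
\sum_l\kappa_l\big(c_{b_l}(\varphi_l)+\tau\varphi_l\big)-\tau(N'-w).
\]
This expression is continuous, convex in $(\varphi_1,\ldots,\varphi_m)$, and affine in $\tau$. By the minimax theorem, the smallest possible value of the main term is
\[
\max_{0\leq\tau\leq d}\Big(\sum_l\kappa_l\psi_{b_l}(\tau)-\tau(N'-w)\Big).
\]
By Lemma \ref{legendreLem}, this maximum is attained at an integer $j$. Since $N-N'<t$, we have
\begin{equation}\label{dual}
\frac{\log r}{n}\leq\sum_l\kappa_l\psi_{b_l}(j)-j(N-w)+O(\gamma N).
\end{equation}

\medskip
\noindent{\bf Step 3: The two conclusions.}\\
Inserting the first bound from \eqref{psiBounds} into \eqref{dual} gives
\begin{equation}\label{admissible}
\frac{\log r}{n}\leq jw-(j-k)_+N+O(\gamma N)=\log R_j+O(\gamma N).
\end{equation}
Inserting the second bound instead, and recalling that $\log\mu=dw-(d-k)N$, we get
\[
\frac{d}{n}\log r\leq DN-\sum_lb_l\kappa_l+j\log\mu+O(\gamma N).
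\]
By the second inequality in \eqref{typeEqn}, $f(N')\leq\sum b_l\kappa_l+\gamma N$. Therefore \eqref{incidencesVsF} implies
\[
I_r(P)\leq\delta^{-O(\gamma)}\,\delta^{-D}r^{-d/n}\mu^j\,\#P,
\]
while \eqref{admissible} says that $R_j\geq\delta^{O(\gamma)}r^{1/n}$. The implicit constants depend only on $d$ and $n$, so the theorem follows when $\gamma$ is a sufficiently small multiple of $\eps$.
\end{proof}

\section{The grid is extremal}\label{gridSec}

In this section we will prove Theorem \ref{sharp}, together with its analogue for $n>1$. Let $P=W^{-1}\ZZ^{d\times n}\cap[0,1)^{d\times n}$, so that $\#P\sim W^{dn}$. We use the sup norm throughout.

The construction has two stages. Down to a scale $\sigma$ we use almost all slopes, and the re-scaled grid remains a well-rounded lattice. Below that scale we use only the slopes that are aligned with one rational $j$-plane of this lattice. The re-scaling is the usual one from Dani's correspondence \cite{Dani}.

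\begin{prop}\label{gridProp}
Let $1\leq j\leq d-1$, and let $\max(1,\mu)\leq\lambda\leq R_j$. There are $\gtrsim\delta^{-D}\mu^j\lambda^{-d}$ slopes $\theta$ for which $P$ is covered by $O(\lambda^{-n}\#P)$ plates with slope $\theta$.
\end{prop}

\begin{proof}
Let $e=e(\min(j,k),j)$ and $h=D-e$. Thus $h=j(d-k)$ if $j\leq k$, and $h=k(d-j)$ if $j\geq k$. In both cases $R_j^d=\mu^j\delta^{-h}$. Define $\sigma\leq1$ by $\lambda=R_j\sigma^{h/d}$. Then $(\sigma/\delta)^h=\lambda^d\mu^{-j}\geq1$, so $\sigma\geq\delta$, and the desired number of slopes is
\begin{equation}\label{slopeCount}
\delta^{-D}\mu^j\lambda^{-d}=\sigma^{-D}(\sigma/\delta)^{e}.
\end{equation}

\medskip
\noindent{\bf Step 1: Coarse slopes.}\\
For $\theta_0\in[0,1]^D$, define a linear map of $\RR^d$ by
\[
\Phi_{\theta_0}(y,z)=W\big(\sigma^{-k/d}(y-\theta_0z),\ \sigma^{(d-k)/d}z\big).
\]
The lattice $\Lambda_{\theta_0}=\Phi_{\theta_0}(W^{-1}\ZZ^d)$ has covolume 1. Suppose that it contains a nonzero vector of norm less than $\eta<1$. Then there is a nonzero $q\in\ZZ^k$ with
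\[
|q|<\eta\sigma^{-(d-k)/d},\qquad\operatorname{dist}(\theta_0q,\ZZ^{d-k})<\eta\sigma^{k/d}.
\]
There are $O(\eta^k\sigma^{-D/d})$ such $q$. For each of them, the second condition holds on a set of $\theta_0$ of measure $O(\eta^{d-k}\sigma^{D/d})$. The set of these $\theta_0$ therefore has measure $O(\eta^d)$.

Fix a small constant $\eta$. We can select $\gtrsim\sigma^{-D}$ matrices $\theta_0\in[\frac14,\frac34]^D$ that are $\sigma$-separated, and for which $\Lambda_{\theta_0}$ has no nonzero vector of norm less than $\eta$. By Minkowski's second theorem, each of these lattices has covering radius $O(1)$.

\medskip
\noindent{\bf Step 2: Fine slopes.}\\
Fix one of these $\theta_0$. Let $U_0$ be a coordinate $j$-plane that is contained in $V_0=\{y=0\}$ if $j\leq k$, and that contains $V_0$ if $j\geq k$. Multiply the standard basis of $U_0$ by a large constant, and replace each vector by a nearest point of $\Lambda_{\theta_0}$. The resulting vectors span a $j$-plane $U$ that is as close to $U_0$ as we wish, and $\Lambda_{\theta_0}\cap U$ has covolume $O(1)$ in $U$.

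The $k$-dimensional subspaces that contain $U$ (if $j\leq k$) or lie in $U$ (if $j\geq k$) form a compact manifold of dimension $e$. It is a small rotation of the corresponding manifold for $U_0$, which passes through $V_0$. Hence it contains $V_{\tilde\theta}$ for a $(\delta/\sigma)$-separated set of $\gtrsim(\sigma/\delta)^e$ matrices $\tilde\theta\in[-\frac1{10},\frac1{10}]^D$.

For each such $\tilde\theta$, let $\theta=\theta_0+\sigma\tilde\theta$. The map $\Phi_{\theta_0}$ sends $B_\theta=\{|z|\leq1,\ |y-\theta z|\leq\delta\}$ to
\[
\big\{|\tilde z|\leq\ell_1,\ |\tilde y-\tilde\theta\tilde z|\leq\ell_2\big\},\qquad\ell_1=W\sigma^{(d-k)/d},\quad\ell_2=\delta W\sigma^{-k/d}\leq\ell_1.
\]
The intersection of this set with $U$ is a symmetric convex body. Its $j$-dimensional volume is $\gtrsim\ell_1^j$ if $j\leq k$, and $\gtrsim\ell_1^k\ell_2^{j-k}$ if $j\geq k$. In both cases this quantity equals $R_j\sigma^{h/d}=\lambda$. A symmetric convex body in $U$ contains at least $2^{-j}$ times its volume, divided by the covolume, many lattice points. We conclude that $B=B_\theta\cap W^{-1}\ZZ^d$ satisfies $\#B\gtrsim\lambda$.

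\medskip
\noindent{\bf Step 3: Counting plates.}\\
As $\theta_0$ and $\tilde\theta$ vary, the matrices $\theta$ lie in $[0,1)^D$ and are $\delta/2$-separated. Hence they give $\gtrsim\sigma^{-D}(\sigma/\delta)^e$ distinct slopes $\theta'=\lfloor\theta\rfloor_N$, which is the number required by \eqref{slopeCount}.

Fix one of them, and suppose that $M$ plates with slope $\theta'$ meet $P$. On $B^n$ we have $|y-\theta'z|\leq(k+1)\delta$. Choose $\gtrsim M$ points $x\in P$ for which the values of $y-\theta'z$ are $3(k+1)\delta$-separated. The sets $x+B^n$ are then disjoint subsets of $W^{-1}\ZZ^{d\times n}$, and they lie in a cube of side-length $O(1)$. Thus $M\lambda^n\lesssim W^{dn}\sim\#P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We argue for general $n$; the theorem is the case $n=1$ and $\lambda=r$. Let $\max(1,\mu)<\lambda\leq W^k$, and let $j$ maximize $\mu^j$ subject to $R_j\geq\lambda$. Since $R_0=1$ and $R_d=\mu$, we have $1\leq j\leq d-1$. Define $\Gamma=\delta^{-D}\mu^j\lambda^{-d}\#P$.

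If $c>0$ is a small constant, then for each slope from Proposition \ref{gridProp}, at least half of the points of $P$ lie in $c\lambda^n$-rich plates. Hence $I_{c\lambda^n}(P)\gtrsim\Gamma$. On the other hand, let $r'=\delta^{-2n\eps}\lambda^n$. Every index that occurs when Theorem \ref{main}$'$ is applied with $r'$ satisfies $R_{j'}\geq\lambda$, so $I_{r'}(P)\leq\delta^{\eps}\Gamma$. For small $\delta$, it follows that the $c\lambda^n$-rich plates with fewer than $r'$ points account for $\gtrsim\Gamma$ incidences. Therefore
\[
\#\TT_{c\lambda^n}(P)\gtrsim\Gamma/r'=\delta^{2n\eps}\,\delta^{-D}\mu^j\lambda^{-d-n}\,\#P.
\]
Replacing $\eps$ by $\eps/3n$ completes the proof.
\end{proof}

\begin{rem}
These results also determine the number of exceptional projections of a well-spaced set. Let $n=1$ and $\pi_\theta(y,z)=y-\theta z$. If $\pi_\theta(P)$ meets at most $\#P/r$ dyadic $\delta$-cubes, with $r\geq 2$, then the slope $\theta$ contributes at least $\#P/2$ to $I_{r/2}(P)$. By Theorem \ref{main}$'$, the number of such slopes is
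\[
\lesssim\delta^{-\eps}\delta^{-D}r^{-d}\max\{\mu^j\colon R_j\geq\delta^\eps r/2\},
\]
and Proposition \ref{gridProp} gives the matching lower bound.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BH} T.~B\'enard and W.~He. Multislicing and effective equidistribution for random walks on some homogeneous spaces. arXiv:2409.03300.

\bibitem{BCT} J.~Bennett, A.~Carbery, and T.~Tao. On the multilinear restriction and Kakeya conjectures. \emph{Acta Math.} 196 (2006), 261--302.

\bibitem{BG} J.~Bourgain and L.~Guth. Bounds on oscillatory integral operators based on multilinear estimates. \emph{Geom. Funct. Anal.} 21 (2011), 1239--1295.

\bibitem{Bra} P.~Bradshaw. An incidence result for well-spaced atoms in all dimensions. arXiv:2009.11765.

\bibitem{CC} E.~Carlen and D.~Cordero-Erausquin. Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities. \emph{Geom. Funct. Anal.} 19 (2009), 373--405.

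\bibitem{Chr} M.~Christ. Estimates for the $k$-plane transform. \emph{Indiana Univ. Math. J.} 33 (1984), 891--910.

\bibitem{CSWZ} A.~Cohen, P.~Shmerkin, H.~Wang, and D.~Zakharov. Spread-out Furstenberg sets II: general configurations and fractal restricted projections. arXiv:2610.13682.

\bibitem{CS} M.~Cs\"ornyei and D.~M.~Stull. Hyperplane incidences and distance sets in higher dimensions. arXiv:2609.38742.

\bibitem{Dani} S.~G.~Dani. Divergent trajectories of flows on homogeneous spaces and Diophantine approximation. \emph{J. Reine Angew. Math.} 359 (1985), 55--89.

\bibitem{DFSU} T.~Das, L.~Fishman, D.~Simmons, and M.~Urba\'nski. A variational principle in the parametric geometry of numbers. \emph{Adv. Math.} 437 (2024).

\bibitem{ET} G.~Elekes and C.~D.~T\'oth. Incidences of not-too-degenerate hyperplanes. \emph{Proc. 21st Symposium on Computational Geometry} (2005), 16--21.

\bibitem{FGR} Y.~Fu, S.~Gan, and K.~Ren. An incidence estimate and a Furstenberg type estimate for tubes in $\RR^2$. arXiv:2107.11937.

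\bibitem{Gan} S.~Gan. Exceptional set estimate through Brascamp--Lieb inequality. \emph{Int. Math. Res. Not.} (2024), 7944--7971.

\bibitem{GOZZ} S.~Guo, C.~Oh, R.~Zhang, and P.~Zorin-Kranich. Decoupling inequalities for quadratic forms. \emph{Duke Math. J.} 172 (2023), 387--445.

\bibitem{GSW} L.~Guth, N.~Solomon, and H.~Wang. Incidence estimates for well spaced tubes. \emph{Geom. Funct. Anal.} 29 (2019), 1844--1863.

\bibitem{HS} M.~Hochman and P.~Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.} 175 (2012), 1001--1059.

\bibitem{KS} T.~Keleti and P.~Shmerkin. New bounds on the dimensions of planar distance sets. \emph{Geom. Funct. Anal.} 29 (2019), 1886--1948.

\bibitem{LS} I.~\L aba and J.~Solymosi. Incidence theorems for pseudoflats. \emph{Discrete Comput. Geom.} 37 (2007), 163--174.

\bibitem{Mal} D.~Maldague. Regularized Brascamp--Lieb inequalities and an application. \emph{Q. J. Math.} 73 (2022). arXiv:1904.06450.

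\bibitem{RW} K.~Ren and H.~Wang. Furstenberg sets estimate in the plane. arXiv:2308.08819.

\bibitem{SV} J.~Solymosi and V.~Vu. Distinct distances in high dimensional homogeneous sets. \emph{Contemp. Math.} 342 (2004), 259--268.

\bibitem{ST} E.~Szemer\'edi and W.~T.~Trotter. Extremal problems in discrete geometry. \emph{Combinatorica} 3 (1983), 381--392.

\bibitem{TZ} S.~Tammen and L.~Zhang. Incidence estimates for tubes in complex space. arXiv:2210.05477.

\end{thebibliography}

\end{document}
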